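\documentclass[12pt]{article}
\usepackage{amsthm,amssymb,amsmath}
\usepackage[width=5.6in,height=8.5in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\FT}{\mathfrak{F}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Sw}{Sw}
\DeclareMathOperator{\dimtot}{dimtot}
\DeclareMathOperator{\mult}{mult}

\title{Kouchnirenko's Formula in Positive Characteristic and Wild Vanishing
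Cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We compute the Milnor number, the number of vanishing cycles and the Swan
conductor of a general isolated hypersurface singularity with a given monomial
support in characteristic $p$. There is no restriction on the support, the
prime or the number of variables, and no nondegeneracy is assumed. The answer is
the stable intersection of piecewise linear functions built from the $p$-adic
absolute values of the minors of the exponents. The multiplicities give the
Milnor number, and the positions of the intersection points give all the
ramification breaks of the monodromy.
\end{abstract}

\emph{keywords}: Milnor number, wild vanishing cycles, stable intersection

\section{Introduction}
Arnold asked for the discrete invariants of a general singularity in terms of
its monomials \cite[Problem 1975-1]{Arn}. Over $\mathbb{C}$, the Milnor number
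$\mu$ is given by Kouchnirenko's formula \cite{Kou}, and it is also the number
of vanishing cycles. Both facts fail in characteristic $p$. The formula needs a
nondegeneracy condition that, for many supports, no polynomial satisfies. And
the space $\Phi$ of vanishing cycles obeys Deligne's formula
$\mu=\dim\Phi+\Sw\Phi$, where the Swan conductor counts the so-called wild
vanishing cycles \cite{Del}. For $x^p+x^q$, with $q>p$ prime to $p$, the three
numbers are $q-1$, $p-1$ and $q-p$. So even monomials above the Newton diagram
matter.

The known results cover the cases close to characteristic zero. Boubakri,
Greuel and Markwig \cite{BGM} prove Kouchnirenko's formula under variants of
nondegeneracy. Mondal \cite[Chapter XI]{Mon} finds the least Milnor number for
every support in characteristic zero; in characteristic $p$ his criterion for
minimality is sufficient but not necessary. For plane curves there are
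conditions that force $\Sw\Phi=0$ \cite{MW,HRS,GP}. Greuel and Nguyen \cite{GN}
observe that the Newton diagram does not detect wild vanishing cycles, and they
ask for a geometric way to tell these from the ordinary ones.

We solve Arnold's problem for $\mu$, $\dim\Phi$ and $\Sw\Phi$ in every positive
characteristic, and we answer the question of Greuel and Nguyen for the general
singularity of each support. To a support and a prime we attach an explicit
finite set of tropical points $w$, each with an integer weight $\nu(w)$ and a
rational number $H(w)\geq0$. We prove that
\[\mu=\sum_w\nu(w),\qquad \dim\Phi=\sum_w\nu(w)(1-H(w)),\qquad
\Sw\Phi=\sum_w\nu(w)H(w).\]
More precisely, the points with $H(w)=b/(1+b)$ account for the part of $\Phi$ of
break $b$ (Theorem~\ref{main}). The proof is a stationary phase argument on a
toric degeneration. Its global antecedent is the computation of nondegenerate
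exponential sums by Adolphson and Sperber \cite{AS89,AS09} and by Denef and
Loeser \cite{DL}.

Section~\ref{sec_basic} collects what we need about vanishing cycles.
Section~\ref{sec_stable} defines the tropical points and their multiplicities.
In Section~\ref{sec_critical} we study a polynomial all of whose terms have a
pole, and in Section~\ref{sec_toric} we remove this restriction. The main
theorem is proved in Section~\ref{sec_main}, where an example is also worked
out. Section~\ref{sec_remarks} discusses its scope.

\section{Some basic notions on Vanishing Cycles}\label{sec_basic}
Let $k$ be an algebraically closed field of characteristic $p>0$. The symbol
$|\cdot|$, applied to a number, is always the $p$-adic absolute value, with
$|p|=1/p$. A property holds for \emph{general} coefficients if it holds on a
dense Zariski open set.

Fix a prime $\ell\neq p$, a finite field $\Lambda$ of characteristic $\ell$ and
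a nontrivial character $\mathbb{F}_p\to\Lambda^*$. Sheaves are \'etale sheaves
of $\Lambda$-modules. We write $\cL(F)$ for the Artin--Schreier sheaf of a
function $F$. Recall that $\cL(F^p)\cong\cL(F)$. A representation $V$ of the
Galois group of $k((t))$ is the sum of its parts $V^b$ of break $b\geq0$, and
\[\Sw V=\sum_b b\dim V^b,\qquad \dimtot V=\dim V+\Sw V.\]
Each $b\dim V^b$ is an integer. For a complex, all these numbers are alternating
sums. They are unchanged by reduction modulo $\ell$, so our results hold for
$\ell$-adic coefficients too.

Let $X\to S$ be of finite type, with $S$ noetherian, and let $\cF$ be a
constructible sheaf on $X$. If $x$ is a geometric point over $s$ and $\eta$ is a
geometric point of the strict localization $S_{(s)}$, put
\[\Psi_{x,\eta}=R\Gamma(X_{(x)}\times_{S_{(s)}}\eta,\cF),\qquad
\Phi_{x,\eta}=\mathrm{Cone}(\cF_x\to\Psi_{x,\eta}).\]
Local acyclicity at $x$ means that all the $\Phi_{x,\eta}$ vanish. If $S$ is a
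curve or a trait and $\eta$ is generic, we get the usual nearby cycles $\Psi_x$.
They commute with proper direct images, smooth inverse images and changes of
trait. We use four further results.

\begin{itemize}
\item[(D)] Let $x$ be an isolated critical point of a function $g$ on a smooth
variety of dimension $n$, with Milnor number $\mu$. The vanishing cycles of
$\Lambda$ at $x$ form a single representation $\Phi$, in degree $n-1$, and
$\dimtot\Phi=\mu$ \cite{Del}.
\item[(L)] The local Fourier transform $\FT=\FT^{(0,\infty)}$ is exact. It takes
a representation of dimension $d$ and break $b$ to one of dimension $(1+b)d$ and
break $b/(1+b)$ \cite[Th\'eor\`eme 2.4.3]{Lau}.
\item[(O)] If $S$ is a smooth curve, the direct image of $\cF$ under
$X_{(x)}\to S_{(s)}$ commutes with every base change. Indeed, this holds after a
modification of $S$ \cite[Th\'eor\`eme 2.1]{Org}.
\item[(S)] Suppose that $\cF$ is universally locally acyclic outside a closed
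subscheme $C$ that is quasi-finite over $S$. If $\eta'$ specializes to $\eta$,
there is a distinguished triangle
\[\Psi_{x,\eta}\longrightarrow\Psi_{x,\eta'}\longrightarrow
\bigoplus_z\Phi_{z,\eta'},\]
where $z$ runs over the points of $C\times_XX_{(x)}$ above $\eta$
\cite[Proposition 2.8]{Sai}. It is stated there for Milnor tubes, which may be
replaced by Milnor fibres by the base change assertion of the same proposition.
\end{itemize}

The first lemma is a known form of stationary phase; compare \cite{Ill}.

\begin{lemma}\label{fourier}
Let $g:X\to\A^1$ be a morphism of $k$-varieties, $x$ a closed point with
$g(x)=0$, and $V$ the nearby cycles of $\cF$ at $x$ with respect to $g$. Let $W$
be the nearby cycles at $x$ of $\cF\otimes\cL(g/t)$ on $X\otimes_kk[[t]]$. Then
$[W]=[\cF_x]-[\FT V]$ in the Grothendieck group. In particular:
\begin{itemize}
\item[(a)] If $\cF_x=0$, then $\dim W=-\dimtot V$.
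\item[(b)] In the situation of (D), $\dim W=(-1)^n\mu$, and $W$ has the same
break multiplicities as $(-1)^n[\FT\Phi]$.
\end{itemize}
\end{lemma}
\begin{proof}
Let $E$ be the direct image of $\cF$ under $X_{(x)}\to\A^1_{(0)}$. Its special
stalk is $\cF_x$ and its generic stalk is $V$. Let $u$ be the coordinate of
$\A^1$. By (O) and the projection formula, $W$ is the complex of nearby cycles
of $E\otimes\cL(u/t)$ at $u=0$. The special stalk of $E$ contributes $\cF_x$.
The extension of $V$ by zero contributes $\FT V[-1]$, by the definition of
$\FT$. For (b), use $[V]=[\Lambda]+(-1)^{n-1}[\Phi]$ and (L).
\end{proof}

The second lemma is a version of the homogeneity argument that is customary for
the Fourier kernel.

\begin{lemma}\label{vanishing}
Let $\Gm$ act on $X$ over $S$. Let $\varepsilon$ be an eigenfunction of the
action that vanishes at a geometric point $x$ with $\cF_x=0$. On
$\Omega=\{(y,z)\in X\times\A^1: 1+z\varepsilon(y)\neq0\}$ define
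$\alpha(y,z)=(1+z\varepsilon(y))\cdot y$. Suppose that
\[\alpha^*\cF\cong\mathrm{pr}^*\cF\otimes\cL(G),\]
where $G$ is regular on $\Omega$ and $\cL(G)$ is not constant on
$\{x\}\times\A^1$. Then $\cF$ is universally locally acyclic at $x$.
\end{lemma}
\begin{proof}
Let $d$ be the weight of $\varepsilon$. The map
\[(y,z)\mapsto\bigl(\alpha(y,z),\,-z(1+z\varepsilon(y))^{-d-1}\bigr)\]
is an involution of $\Omega$, so $\alpha$ is smooth. Assume that $S=S_{(s)}$.
Then $\Psi_{x,\eta}$ is the stalk at $x$ of $R\iota_*\iota^*\cF$, where
$\iota:X_\eta\to X$. This complex commutes with smooth inverse images and with
tensor products by lisse sheaves. Both $\alpha$ and $\mathrm{pr}$ contract
$\{x\}\times\A^1$ to $x$. Hence, on this line, the constant sheaf
$M=H^i(\Psi_{x,\eta})$ is isomorphic to $M\otimes\cL(G)$. The latter has no
nonzero global sections, so $M=0$. The hypotheses are stable under base change.
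\end{proof}

\section{The $p$-adic Stable Intersection}\label{sec_stable}
Let $g_1,\ldots,g_n$ be convex piecewise affine functions on $\R^n$ with
rational slopes. The multiplicity of $w$ in the stable intersection of their
tropical hypersurfaces is the mixed volume of the subdifferentials,
\[\mult_w(g_1,\ldots,g_n)=MV(\partial g_1(w),\ldots,\partial g_n(w)),\]
where $MV(\Delta,\ldots,\Delta)=n!\,\mathrm{vol}(\Delta)$; see \cite{MS}. The
sum over all $w$ is the mixed volume of the Newton polytopes. We extend
$\mult_w$ by multilinearity to differences of convex functions, that is, to all
continuous piecewise affine functions. Two standard properties will be used.

\begin{itemize}
\item[(M1)] Take a complete unimodular fan, centered at $w$, such that near $w$
each $g_i$ is affine on each maximal cone $\sigma$, with linear part
$g_{i,\sigma}$. Let $e_\sigma$ be the product of the linear forms dual to the
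generators of $\sigma$. The localization formula on the toric variety of the fan
\cite{Bri} reads
\[\mult_w(g_1,\ldots,g_n)=\sum_\sigma g_{1,\sigma}\cdots g_{n,\sigma}/e_\sigma.\]
So the multiplicity depends only on the product $g_1\cdots g_n$ near $w$, and it
does so linearly.
\item[(M2)] If $g_1,\ldots,g_r$ depend only on the first $r$ coordinates, the
multiplicity is that of $g_1,\ldots,g_r$ in $\R^r$ times that of the
restrictions of $g_{r+1},\ldots,g_n$ to the fibre through $w$.
\end{itemize}

Let $(a_j)_{j\in J}$ be a finite family in $\Z^n$, repetitions allowed. For
$h\in\R^J$ put $h_j^+=\max(h_j,0)$ and consider the seminorm
\[\|v\|_h=\max_j\,h_j^+\,|\la a_j,v\ra|,\qquad v\in\Q_p^n.\]
Write $|a_{j_1}\wedge\cdots\wedge a_{j_i}|$ for the largest $p$-adic absolute
value of an $i\times i$ minor of these vectors. Set $\varphi_0=1$ and
\[\varphi_i(h)=\max_{j_1,\ldots,j_i}|a_{j_1}\wedge\cdots\wedge a_{j_i}|\,
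h_{j_1}^+\cdots h_{j_i}^+,\qquad s_i=\varphi_i/\varphi_{i-1},\]
with $s_i=0$ if $\varphi_i=0$. An empty maximum is $0$. The product
$s_1\cdots s_n=\varphi_n$ is the determinant of the seminorm, that is, the
induced seminorm of a generator of $\bigwedge^n\Z^n$.

\begin{lemma}\label{elimination}
Let $r$ be the rank of $\{a_j:h_j>0\}$.
\begin{itemize}
\item[(a)] There are vectors $v_1,\ldots,v_n\in\Z^n$ that form a basis modulo
$p$, and pivots $j_1,\ldots,j_r\in J$, such that $\la a_{j_i},v_l\ra=0$ for
$l>i$ and
\[s_i=\|v_i\|_h=h_{j_i}|\la a_{j_i},v_i\ra|\quad(i\leq r),\qquad
s_i=\|v_i\|_h=0\quad(i>r).\]
The $v_i$ belong to a finite set $\mathcal{V}$ that does not depend on $h$.
\item[(b)] The function $s_1+\cdots+s_i$ is convex and piecewise linear. Namely,
\begin{equation}\label{convex}
s_1+\cdots+s_i=\max\ \sum_{l=1}^{d}
\frac{|a_{j_1}\wedge\cdots\wedge a_{j_l}|}
{|a_{j_1}\wedge\cdots\wedge a_{j_{l-1}}|}\,h_{j_l},
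\end{equation}
where the maximum is over all linearly independent sequences of length
$0\leq d\leq i$.
\end{itemize}
\end{lemma}
\begin{proof}
Start from the standard basis. At step $i$, choose $j$ and $l\geq i$ that
maximize $h_j^+|\la a_j,v_l\ra|$. Put $j_i=j$ and exchange $v_i$ with $v_l$.
Then subtract from each later vector the multiple of $v_i$ that makes it
orthogonal to $a_{j_i}$. The multipliers lie in $\Z_{(p)}$. After $r$ steps the
remaining vectors have seminorm zero, and $\|v_1\|_h\geq\cdots\geq\|v_n\|_h$. In
this basis, each weighted $i\times i$ minor is at most
$\|v_1\|_h\cdots\|v_i\|_h$, and the triangular minor of the first $i$ pivots
attains this bound. So $s_i=\|v_i\|_h$. There are finitely many sequences of
choices, and the denominators are prime to $p$. This proves (a).

The pivots show that the left side of \eqref{convex} is at most the right side.
Conversely, take any independent sequence and replace $h$ by $h^+$ in its terms.
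The $l$-th quotient is the $p$-adic distance from $a_{j_l}$ to the span of its
predecessors, so it does not decrease if some predecessors are deleted. Hence
the product of any $e$ terms is at most $\varphi_e=s_1\cdots s_e$. Weak
logarithmic majorization implies weak majorization, so the sum of the terms is
at most $s_1+\cdots+s_i$.
\end{proof}

\begin{definition}\label{mass}
Given $\gamma\in\Q^J$, put $h_j(w)=\gamma_j-\la a_j,w\ra$. The \emph{$p$-adic
multiplicity} of $w\in\R^n$ is
\[m(w)=\mult_w(s_1\circ h,\ldots,s_n\circ h).\]
If $n=0$, the only point has multiplicity $1$.
\end{definition}

By \eqref{convex}, $m$ has finite support and each $m(w)$ is an explicit
alternating sum of mixed volumes. Given $w$, we will always write
\[P=\{j:h_j(w)>0\},\qquad Z=\{j:h_j(w)=0\}.\]
Let $M_P$ be the saturation in $\Z^n$ of the lattice spanned by the $a_j$,
$j\in P$, and let $\bar w$ be the restriction of $w$ to $M_P$. We denote by
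$m_P$ the multiplicity for the subfamily $P$ in the lattice $M_P$. We denote by
$Z/P$ the family of the images of the $a_j$, $j\in Z$, in $\Z^n/M_P$, taken with
$\gamma=0$.

\begin{lemma}\label{rules}
The $p$-adic multiplicity has the following properties.
\begin{itemize}
\item[(a)] It does not change if a pair $(a_j,\gamma_j)$ is replaced by
$(pa_j,p\gamma_j)$, or if $\Z^n$ is replaced by a sublattice of $p$-power index
that contains all the $a_j$.
\item[(b)] $m(w)=m_P(\bar w)\,m_{Z/P}(0)$.
\item[(c)] Suppose that $\gamma=0$ and that the $a_j$ are linearly independent.
If they are $n$ in number, $m(0)$ is the prime-to-$p$ part of the index of the
lattice they span. Otherwise $m(0)=0$.
\item[(d)] The sum $\sum_wm(w)$ does not depend on $\gamma$.
\end{itemize}
\end{lemma}
\begin{proof}
The first operation in (a) preserves the seminorm. The second multiplies
$\varphi_n$ by the index and divides normalized volumes by it, so (M1) applies.

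For (b), run the elimination at a point close to $w$, where the $h_j^+$,
$j\notin P$, are small. The first $r$ pivots lie in $P$, so $s_1,\ldots,s_r$ are
the functions of the family $P$. The remaining vectors are a $\Z_{(p)}$-basis of
the orthogonal of $M_P$, so $s_{r+1},\ldots,s_n$ are the functions of the images
of the $a_j$, $j\in Z$. Now use (M2).

In (c), $\varphi_n$ is $|\det(a_j)|\prod h_j^+$ or zero, and (M1) applies again.
Finally, the Newton polytopes of the functions \eqref{convex}, composed with
$h$, do not depend on $\gamma$. This gives (d).
\end{proof}

The breaks will be read from one more function. A \emph{circuit} is a nonzero
rational relation $\sum\lambda_ja_j=0$ of minimal support.

\begin{lemma}\label{height}
The function
\[H(h)=\max_{\lambda\ \mathrm{circuit}}\ \Bigl|\sum_j\lambda_j\Bigr|\,
\min_{\lambda_j\neq0}\frac{h_j^+}{|\lambda_j|}\]
is continuous and piecewise linear, and
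$H(h)=\min_{v\in\Q_p^n}\max_jh_j^+|1-\la a_j,v\ra|$.
\end{lemma}
\begin{proof}
The first claim is clear. For the second we may discard the indices with
$h_j\leq0$. The minimum is the distance from $(1,\ldots,1)$ to the subspace
$\{(\la a_j,v\ra)_j\}$ for the norm $\max h_j|x_j|$. By the ultrametric
Hahn--Banach theorem, this distance is the maximum of
$|\sum\lambda_j|/\max_j(|\lambda_j|/h_j)$ over all nonzero $p$-adic relations
$\lambda$. Given $\lambda$, choose a circuit $\lambda'$ supported inside its
support, and scale it so that $|\lambda'_j|\leq|\lambda_j|$ for all $j$ and
$\lambda'_j=\lambda_j\neq0$ for some $j$. Subtracting and repeating, we write
$\lambda$ as a sum of multiples of circuits that are bounded by $\lambda$ in
each coordinate. So the maximum is attained at a circuit.
\end{proof}

\section{Critical Points of a General Polynomial}\label{sec_critical}
Let $T=\Gm^n$ and
\begin{equation}\label{lift}
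F=\sum_{j\in J}c_j\,t^{-\gamma_j}x^{a_j},\qquad c_j\in k^*.
\end{equation}
At a point of valuation $w$, the $j$-th term has a pole of order $h_j(w)$. We
work over $R=k[[\pi]]$, where $\pi^e=t$ and $e$ is as divisible as needed. Terms
with $a_j=0$ affect neither the dimensions of nearby cycles nor $m$, and we omit
them in the proofs.

\begin{proposition}\label{poles}
Suppose that all the $\gamma_j$ are positive and that the $a_j$ span $\Q^n$. For
general $c$, the nearby cycles of $\cL(F)$ on $T_R$ have finite support, and
\[\sum_{y\in T(k)}\dim\Psi_y=(-1)^n\,m(0).\]
\end{proposition}
\begin{proof}
Raising a term of $F$ to the $p$-th power does not change $\cL(F)$. An isogeny
of tori of $p$-power degree does not change the \'etale site. By
Lemma~\ref{rules}(a), we may therefore assume that
\begin{equation}\label{window}
\max_j\gamma_j<p\min_j\gamma_j,\qquad\text{and that the $a_j$ span
$\mathbb{F}_p^n$.}
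\end{equation}
For $h$ close to $\gamma$, every pivot entry in the elimination is then a
$p$-adic unit. Thus $\varphi_n(h)=\prod_{j\in B}h_j$, where $B$ is a basis of
$\mathbb{F}_p^n$ chosen greedily for the weights $h_j$. Let $v_i$ and $s_i$ be
given by Lemma~\ref{elimination} for $h=\gamma$. Note that $p$ divides
$\la a_j,v_i\ra$ whenever $\gamma_j>s_i$. Consider the residual equations
\[g_i=\sum_{j:\ \gamma_j=s_i}\la a_j,v_i\ra\,c_jx^{a_j}=0,\qquad
i=1,\ldots,n.\]

First we show that, for general $c$, they define a finite subscheme of $T$ of
length $m(0)$. Write $(g_1,\ldots,g_n)=\sum c_jx^{a_j}b_j$ with $b_j\in k^n$.
Filter $k^n$ by the spans of the sets $\{a_j:\gamma_j\geq\theta\}$. Then $b_j$
is the class of $a_j$ in degree $\gamma_j$ of the associated graded space. So
the bases among the $b_j$ are the bases modulo $p$ of largest $\gamma$-weight.
Take a complete unimodular fan such that the forms $\la a_j,\cdot\ra$ are
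totally ordered on each maximal cone $\sigma$. Let $B_\sigma$ be the basis among
the $b_j$ chosen greedily for the weights $-\la a_j,\cdot\ra$. Near $0$ in
$\sigma$ we have $\varphi_n(h(w))=\prod_{j\in B_\sigma}h_j(w)$.

On the toric variety of the fan, the rational sections $x^{a_j}b_j$ of the
trivial bundle generate an equivariant vector bundle $\mathcal{E}$ of rank $n$.
Indeed, those with $j\in B_\sigma$ are a frame on the chart of $\sigma$, by the
greedy choice. The localization formula and (M1) give
\[\deg c_n(\mathcal{E})=\sum_\sigma\frac{1}{e_\sigma}
\prod_{j\in B_\sigma}(-\la a_j,\cdot\ra)=m(0).\]
Since these sections generate $\mathcal{E}$, a dimension count shows that a
general combination of them has finitely many zeros, none on the boundary. So
the length is $m(0)$.

It remains to show that $(-1)^n\dim\Psi_y$ is the length of this scheme at $y$.
Put $\eta_j=e\gamma_j-1$ and $\theta_i=es_i-1$. By \eqref{window}, for large $e$
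we have $\theta_i\geq1$ and $p\theta_i>\eta_j$ for all $i,j$. Over the plane $S$
with coordinates $\pi,\rho$ consider
\[g=\sum_jc_j\pi^{-\eta_j}x^{a_j},\qquad
G_i=\sum_j\la a_j,v_i\ra\,c_j\pi^{\theta_i-\eta_j}x^{a_j}.\]
Each $G_i$ is a polynomial in $\pi$ with constant term $g_i$. Let $\cF$ be the
sheaf $\cL(g/\rho)$, extended by zero from $\{\pi\rho\neq0\}$ to $T\times S$. On
the diagonal $\pi=\rho$ we have $g/\rho=F$.

The sheaf $\cF$ is universally locally acyclic outside
$C=\{G_1=\cdots=G_n=0\}$. This is clear where $\pi\rho\neq0$. At a point where
$\pi\rho=0$ and $G_i\neq0$, let $\Gm$ act through the cocharacter $v_i$, and
take $\varepsilon=\rho\pi^{\theta_i}$. The map $\alpha$ of Lemma~\ref{vanishing}
changes $g/\rho$ by
\[\sum_jc_j\rho^{-1}\pi^{-\eta_j}x^{a_j}
\bigl((1+z\varepsilon)^{\la a_j,v_i\ra}-1\bigr).\]
If $p$ divides the exponent, the last factor is divisible by $\varepsilon^p$. If
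not, then $\eta_j\leq\theta_i$. So the sum is regular and congruent to $zG_i$
modulo $\pi\rho$, and the lemma applies. In particular $\Psi_y=0$ unless all the
$g_i$ vanish at $y$.

Suppose that they do, and put $x=(y,0)$. Near $x$, the scheme $C$ is
quasi-finite over $S$. Let $\eta'$, $\delta$ and $\xi$ be geometric generic
points of $S_{(0)}$, of the diagonal and of the line $\rho=0$. There are no
vanishing cycles above $\delta$, and $\cF$ is zero above $\xi$. Applying (S) to
$\delta$ and to $\xi$, we get
\[\Psi_y=\Psi_{x,\delta}\cong\Psi_{x,\eta'}\cong\bigoplus_z\Psi_{z,\eta'}.\]
Here $z$ runs over the critical points of $g$, over the algebraic closure of
$k((\pi))$, that specialize to $y$. By Lemma~\ref{fourier}(b), with $\rho$ in
place of $t$, we have $\dim\Psi_{z,\eta'}=(-1)^n\mu(g,z)$. The $G_i$ generate
the Jacobian ideal of $g$ once $\pi$ is inverted. At $y$ they define a complete
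intersection that is finite, hence flat, over $k[[\pi]]$. So $\sum_z\mu(g,z)$ is
the length of $\{g_1=\cdots=g_n=0\}$ at $y$.
\end{proof}

The count in the first half of this proof is of a known kind. That general
residual coefficients realize the stable intersection, in any characteristic, is
shown for two plane curves in \cite{Tab}. Systems whose equations share their
coefficients are counted by Esterov \cite{Est} and, with toric vector bundles,
by Kaveh and Spink \cite{KS}. Changes of lattice of $p$-power index are used in
\cite{AS09}. The link between separate Frobenius twists of monomials and the
$p$-adic values of their minors appears in \cite{BDP}.

\section{Nearby Cycles on a Toric Model}\label{sec_toric}
Now let $F$ be any polynomial \eqref{lift}. Consider the affine functions
\[w_i,\qquad h_j(w),\qquad
h_i(w)|\la a_i,v\ra|-h_j(w)|\la a_j,v\ra|\quad(v\in\mathcal{V}),\]
together with the differences of the sums that occur in \eqref{convex}. Their
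signs cut $\R^n$ into a polyhedral complex $\Pi$. Each $s_i\circ h$ is affine on
each cell, so $m$ is supported on the vertices.

The complex defines a proper toric scheme $\cX$ over $R$; see
\cite[\S7]{Gub}. The chart $\cX_\tau$ of a cell $\tau$ is the spectrum of the
algebra generated by the monomials $t^dx^a$ whose order $d+\la a,w\ra$ is
nonnegative on $\tau$. The special fibre is the disjoint union of orbits
$O_\tau$. A monomial regular on $\cX_\tau$ is a unit if its order is zero on all
of $\tau$, and it vanishes on $O_\tau$ otherwise. Extend $\cL(F)$ by zero from
the torus of the generic fibre, let $\Psi$ be its nearby cycles, and put
$\chi(\tau)=\chi_c(O_\tau,\Psi)$.

The sets $P$ and $Z$ are constant on the relative interior of $\tau$. Let $F_P$
and $F_Z$ be the corresponding parts of $F$, and let $\Psi^P$ be the nearby
cycles of $\cL(F_P)$. As $F-F_P$ is regular on $\cX_\tau$ and equals $F_Z$ on
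$O_\tau$,
\begin{equation}\label{split}
\Psi|_{O_\tau}\cong\Psi^P|_{O_\tau}\otimes\cL(F_Z).
\end{equation}

\begin{lemma}\label{cells}
For general $c$, we have $\chi(\tau)=0$ whenever $\dim\tau>0$.
\end{lemma}
\begin{proof}
Let $D$ be the vector space parallel to $\tau$. It is orthogonal to the $a_j$,
$j\in Z$.

Suppose first that $D$ is also orthogonal to the $a_j$, $j\in P$. By
\eqref{split} we may replace $F$ by $F_P+F_Z$. Let $\Gamma$ be a subgroup of
order $\ell^d$ of the subtorus defined by $D$. It preserves $F$, acts freely on
the torus and fixes $O_\tau$ pointwise. Since $\Lambda$ has characteristic
$\ell$, the module $\Lambda[\Gamma]$ is an iterated extension of $\ell^d$
trivial modules. So the direct image of our sheaf on $\cX_\tau/\Gamma$ is an
iterated extension of $\ell^d$ copies of one sheaf. Hence $\ell^d$ divides
$\chi(\tau)$ for every $d$, and $\chi(\tau)=0$.

In the remaining case we show that $\Psi^P$ vanishes on $O_\tau$. Take $r$,
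$v_i$ and $j_i$ from Lemma~\ref{elimination} at an interior point of $\tau$. Fix
$i\leq r$. When $\la a_j,v_i\ra\neq0$, write it as $q_jb_j$, with $q_j$ a power
of $p$ and $b_j$ prime to $p$. Put
\[\varepsilon=(t^{-\gamma_{j_i}}x^{a_{j_i}})^{-1/q_{j_i}},\qquad
\xi_j=\varepsilon^{q_j}\,t^{-\gamma_j}x^{a_j}.\]
These are monomials once we adjoin $a_{j_i}/q_{j_i}$ to the lattice. This
changes $\cX_\tau$ by a universal homeomorphism, and $v_i$ remains a
cocharacter. The order of $\varepsilon$ is $\|v_i\|_{h(w)}$, so $\varepsilon$ is
regular and vanishes on $O_\tau$. Each $\xi_j$ is regular, and it is a unit
exactly for $j$ in
\[P_i=\{j\in P:h_j|\la a_j,v_i\ra|=\|v_i\|_h\}.\]
Let $\Gm$ act through $v_i$. The map $\alpha$ of Lemma~\ref{vanishing} changes
$F_P$ by a regular function, whose value at $y\in O_\tau(k)$ is
$\sum_{j\in P_i}b_jc_j\xi_j(y)z^{q_j}$. This has the same Artin--Schreier sheaf
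as $E_i(y)z$, where
\[E_i(y)=\sum_{j\in P_i}b_j\,(c_j\xi_j(y))^{1/q_j}.\]
So $\Psi^P_y=0$ unless $E_1(y)=\cdots=E_r(y)=0$.

The exponents of the units $\xi_j$ lie in $(M_P\otimes\Q)\cap D^\perp$, which
has dimension at most $r-1$. After raising them to a $p$-power, the equations
are thus polynomial in $c$ and in a point of a torus of dimension at most $r-1$.
The set $P_i$ contains $j_i$ and no earlier pivot. Therefore the equations
determine $c_{j_r},\ldots,c_{j_1}$, in this order, from that point and the other
coefficients. The $c$ for which there is a solution lie in a set of dimension at
most $\#J-1$.
\end{proof}

\begin{theorem}\label{phase}
For general $c$, every vertex $w$ satisfies $\chi(w)=(-1)^nm(w)$. Consequently,
if $\cL(F)$ is extended by zero to $\A^n_R$, its nearby cycles at the origin
have dimension
\[(-1)^n\sum_{w\in\R^n_{>0}}m(w).\]
\end{theorem}
\begin{proof}
For a family $\mathbf{a}$ of characters of a torus, let $\chi_{\mathbf{a}}$ be
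the Euler characteristic with compact supports of $\cL(\sum c_jx^{a_j})$ for
general $c$. It is well defined by constructibility, and it is unchanged by
extension of $k$.

The chart of a vertex $w$ is a torus over $R$. It maps smoothly onto the torus
with character lattice $M_P$, of rank $r$, and $F_P$ is a function on the
latter. By Proposition~\ref{poles}, $\Psi^P$ is the inverse image of a complex
with finite support, whose stalk dimensions add up to $(-1)^rm_P(\bar w)$. This
support depends only on the $c_j$, $j\in P$. So the restriction of $F_Z$ to each
fibre over it has general coefficients, and \eqref{split} gives
\begin{equation}\label{vertex}
\chi(w)=(-1)^r\,m_P(\bar w)\,\chi_{Z/P}.
\end{equation}
By Lemma~\ref{rules}(b), it is enough to prove that every family $\mathbf{a}$ in
$\Z^n$, taken with $\gamma=0$, satisfies
\begin{equation}\label{global}
\chi_{\mathbf{a}}=(-1)^n\,m_{\mathbf{a}}(0).
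\end{equation}

Suppose that the $a_j$ are independent. If they are fewer than $n$, a factor
$\Gm$ splits off and $\chi_{\mathbf{a}}=0$. Otherwise they define an isogeny of
tori. The direct image of the constant sheaf under it is, after enlarging
$\Lambda$, an iterated extension of Kummer sheaves, as many as the separable
degree. By the K\"unneth and Grothendieck--Ogg--Shafarevich formulas, each of
them contributes $(-1)^n$. So \eqref{global} follows from Lemma~\ref{rules}(c).

For an arbitrary family we choose auxiliary exponents $\gamma\in\Z^J$. For a
fixed subset $P$, a point $\bar w$ with $m_P(\bar w)\neq0$ is the value of one
of finitely many linear functions of $(\gamma_j)_{j\in P}$. If $\lambda$ is a
circuit of $Z/P$ at a vertex over $\bar w$, then
\[\sum_{j\in Z}\lambda_j\gamma_j=\Bigl\la\sum_{j\in Z}\lambda_ja_j,\bar
w\Bigr\ra,\]
which is a nontrivial linear condition on $\gamma$. Take $\gamma$ outside these
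finitely many hyperplanes. At each vertex, either $m_P(\bar w)=0$ or $Z/P$ is
independent. In both cases \eqref{vertex} gives $\chi(w)=(-1)^nm(w)$. For
general $c$, the point $(c_jt^{-\gamma_j})$ lies in the open set that defines
$\chi_{\mathbf{a}}$. By proper base change and Lemma~\ref{cells},
$\chi_{\mathbf{a}}=(-1)^n\sum_wm(w)$. Lemma~\ref{rules}(d) now gives
\eqref{global}.

For the last assertion, the charts of the cells contained in $\R^n_{\geq0}$ form
a scheme that is proper over $\A^n_R$. Its fibre over the origin of the special
fibre is the union of the $O_\tau$ such that the relative interior of $\tau$
lies in $\R^n_{>0}$. Apply proper base change and Lemma~\ref{cells}.
\end{proof}

\section{Computation of the Vanishing Cycles}\label{sec_main}
Let $A\subset\Z^n_{\geq0}\setminus\{0\}$ be finite. For
$I\subseteq\{1,\ldots,n\}$, let $A_I$ be the set of points of $A$ whose
coordinates outside $I$ are zero. Regard it as a family in $\Z^I$ and put
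\[h_a(w)=1-\la a,w\ra,\qquad a\in A_I,\quad w\in\R^I_{>0}.\]
Let $m_I(w)$ and $H(w)=H(h(w))$ be given by Definition~\ref{mass} and
Lemma~\ref{height} for this family. Define
\[\nu(w)=(-1)^{n-\#I}\,m_I(w).\]
Thus $\nu$ is a finitely supported function on the disjoint union of the open
orthants $\R^I_{>0}$. The empty set contributes one point, with $\nu=(-1)^n$ and
$H=0$. Both $\nu$ and $H$ depend only on $A$ and $p$.

\begin{theorem}\label{main}
Suppose that some polynomial over $k$ with support in $A$ has an isolated
critical point at the origin. Let $f=\sum_{a\in A}c_ax^a$ have general
coefficients, and let $\Phi$ be its space of vanishing cycles at the origin.
Then, for every $b\geq0$,
\[\dim\Phi^b=\frac{1}{1+b}\sum_{w:\ H(w)=b/(1+b)}\nu(w).\]
Moreover,
\[\mu(f)=\sum_w\nu(w),\quad \dim\Phi=\sum_w\nu(w)(1-H(w)),\quad
\Sw\Phi=\sum_w\nu(w)H(w).\]
\end{theorem}
\begin{proof}
The Milnor number is upper semicontinuous, so it is finite for general $c$. Let
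$W$ be the nearby cycles of $\cL(f/t)$ at the origin, and put
$d_\beta=(-1)^n\dim W^\beta$. By Lemma~\ref{fourier}(b) and (L), we have
$d_\beta=0$ for $\beta\geq1$, and $d_\beta=(1+b)\dim\Phi^b$ for
$\beta=b/(1+b)$. All the assertions follow if we prove that $d_\beta$ equals
\[\nu_\beta=\sum_{H(w)=\beta}\nu(w)\]
for every $\beta\geq0$.

Decompose $\A^n$ into its coordinate tori. Then $[W]=\sum_I[W_I]$, where $W_I$
is the complex of nearby cycles at the origin of $\cL(f_I/t)$, extended by zero
from $\Gm^I$ to $\A^I$, and $f_I$ is the part of $f$ supported in $A_I$.
Theorem~\ref{phase} gives $\dim W_I=(-1)^{\#I}\sum_wm_I(w)$. Hence
\begin{equation}\label{total}
\mu(f)=\sum_\beta d_\beta=\sum_\beta\nu_\beta.
\end{equation}

To find the breaks we add one variable. Let $N$ and $Q$ be positive integers
prime to $p$, and consider
\[F=z^{-N}f_I(x)+c'z^{-Q}+c''z/t\]
on $\Gm^I\times\Gm$. Let $\cF$ be the extension by zero of
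$\cL(z^{-N}f_I+c'z^{-Q})$ to $\A^I\times\A^1$. Its nearby cycles at the origin
with respect to $z$ are
\[V_I=[N]^*W_I\otimes\cL(c'z^{-Q}),\]
where $[N]^*$ is the inverse image under $z\mapsto z^N$. By
Lemma~\ref{fourier}(a) and Theorem~\ref{phase}, for general $(c,c',c'')$,
\begin{equation}\label{auxiliary}
\dimtot V_I=(-1)^{\#I}\sum_{(u,\zeta)\in\R^I_{>0}\times\R_{>0}}
\widetilde m(u,\zeta),
\end{equation}
where $\widetilde m$ is the $p$-adic multiplicity attached to $F$.

Let us compute $\widetilde m$. The pole orders of the terms of $F$ are
$\widetilde h_a=N\zeta-\la a,u\ra$, $Q\zeta$ and $1-\zeta$. The seminorm on
$\Q_p^I\times\Q_p$ restricts on $\Q_p^I$ to the seminorm of $A_I$ with weights
$\widetilde h$. Since $N$ and $Q$ are $p$-adic units, Lemma~\ref{height} shows
that the quotient seminorm of the last basis vector is
\[g(u,\zeta)=\max\{1-\zeta,\ Q\zeta,\ H(\widetilde h)\}.\]
The determinant of a seminorm is the product of the determinants on a subspace
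and on the quotient. So, by (M1),
\[\widetilde m(u,\zeta)=\mult_{(u,\zeta)}
(s_1\circ\widetilde h,\ldots,s_{\#I}\circ\widetilde h,\ g),\]
where the $s_i$ are the functions of $A_I$. Write $u=N\zeta w$. The functions
$s_i\circ\widetilde h$ are homogeneous of degree one. Near $(u,\zeta)$ they
become constant in the direction $(Nw,1)$ after subtracting linear functions,
which does not affect multiplicities. Their multiplicity on the slice where
$\zeta$ is fixed is $m_I(w)$. On the ray through $(Nw,1)$, the function $g$ is
\[\max\{1-\zeta,\ \zeta\max(Q,NH(w))\}.\]
It has one corner, where the slope increases by $1+\max(Q,NH(w))$. By (M2),
after a shear of determinant one, the points of this ray contribute
$m_I(w)(1+\max(Q,NH(w)))$ to the sum in \eqref{auxiliary}.

Now add \eqref{auxiliary} over all $I$. The operation $[N]^*$ multiplies breaks
by $N$, and $\cL(c'z^{-Q})$ has break $Q$. If $r=Q/N$ is not a break of
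$\FT\Phi$, we obtain
\[\sum_\beta d_\beta(1+\max(Q,N\beta))=\sum_\beta\nu_\beta(1+\max(Q,N\beta)).\]
Together with \eqref{total}, this says that
\begin{equation}\label{breaks}
\sum_\beta(d_\beta-\nu_\beta)\max(r,\beta)=0.
\end{equation}
The breaks of $\FT\Phi$ lie in $[0,1)$, and their denominators are at most the
number \eqref{total}. So there is a finite set $B\ni0$, independent of the
general $c$, outside which $d_\beta$ and $\nu_\beta$ vanish. Choose two values
$r=Q/N$ in each connected component of $\R_{>0}\setminus B$. This imposes
finitely many open conditions on $c$. On each component, the left side of
\eqref{breaks} is affine in $r$, with slope $\sum_{\beta<r}(d_\beta-\nu_\beta)$.
All these slopes are zero, so $d_\beta=\nu_\beta$ for every $\beta$.
\end{proof}

By semicontinuity, $\sum\nu(w)$ is the least Milnor number of a polynomial with
support in $A$. For a plane curve with $r$ branches and delta invariant $\delta$
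one has $\dim\Phi=2\delta-r+1$ \cite{Del,MW}, and we get the following.

\begin{corollary}
In the situation of Theorem~\ref{main}, $f$ has no wild vanishing cycles if and
only if $\sum\nu(w)H(w)=0$. If $n=2$, then
\[2\delta-r+1=\sum_w\nu(w)(1-H(w)),\]
and Milnor's formula $\mu=2\delta-r+1$ fails by exactly $\sum\nu(w)H(w)$.
\end{corollary}

\begin{example}
Let $p=3$ and $f=c_1x^3+c_2y^4+c_3x^2y^2+c_4x^5$, with exponents
$a_1,\ldots,a_4$. The points with $\nu\neq0$ are:
\[\begin{array}{c|c|c|c|r|c}
I&w&P&Z&\nu&H\\ \hline
\emptyset& & & &1&0\\
\{1\}&1/3&\emptyset&\{1\}&-1&0\\
\{1\}&1/6&\{1,4\}&\emptyset&-4&1/2\\
\{2\}&1/4&\emptyset&\{2\}&-4&0\\
\{1,2\}&(1/3,1/4)&\emptyset&\{1,2\}&4&0\\
\{1,2\}&(1/6,1/3)&\{1,4\}&\{3\}&8&1/2\\
\{1,2\}&(2/9,2/9)&\{1,2,3\}&\emptyset&6&1/3
\end{array}\]
For instance, the last point comes from the circuit $4a_1+3a_2-6a_3=0$. There
$h_1=3h_2=3h_3=1/3$, and the multiplicity is the normalized area of the triangle
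with vertices $a_1/3$, $a_2$, $a_3$.

The theorem gives $\mu=10$, $\dim\Phi=6$ and $\Sw\Phi=4$. The break $1/2$ has
multiplicity four, the break $1$ has multiplicity two, and there is no tame
part. The first two numbers can be checked directly. The partial derivatives
$2x(c_3y^2+c_4x^3)$ and $y(c_2y^2+2c_3x^2)$ meet with multiplicity $3+3+4=10$.
The curve is a branch with semigroup $\la3,4\ra$, so $2\delta=6$. The classical
Newton number of $f$ is $6$.
\end{example}

\section{Some Remarks}\label{sec_remarks}

\begin{remark}
The points with $P=\emptyset$ are those of Kouchnirenko's formula. They are the
normals, scaled to height one, of the facets of the Newton diagrams of the
$f_I$, and they have $H=0$. If such a facet is a simplex that contains no other
point of $A$, its multiplicity is the prime-to-$p$ part of the classical one, by
Lemma~\ref{rules}. At the other points, the hyperplane $\la a,w\ra=1$ cuts
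through the Newton polyhedron. Wild vanishing cycles come only from hyperplanes
that leave below them a circuit with $\sum\lambda_a\neq0$.
\end{remark}

\begin{remark}
The singularity need not be isolated. Replace $[\Phi]$ by $(-1)^{n-1}$ times the
class of the complex of vanishing cycles at the origin, and $\mu$ by
$\dimtot\Phi$. Lemma~\ref{fourier} still gives the breaks of $W$, and the proof
of Theorem~\ref{main} goes through if we impose the open conditions for all
pairs $(N,Q)$. So the formulas hold for every support, provided that the
coefficients avoid countably many hypersurfaces.
\end{remark}

\begin{remark}
Two questions are not treated here. We determine the dimension of the tame part
of $\Phi$, but not the characters that occur in it; these would give an analogue
of Varchenko's formula \cite{Var} for the zeta function of the monodromy. Also,
the theorem concerns general coefficients. For special ones it only bounds $\mu$
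from below, and it does not decide whether there are wild vanishing cycles.
\end{remark}

\end{document}
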